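# The Artin groups that are fundamental groups of algebraic varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kapovich and Millson proved that infinitely many Artin groups are not fundamental groups of smooth complex algebraic varieties. We determine exactly which ones are: those whose irreducible factors are all spherical, affine or free. The list does not grow if one allows normal varieties, quasi-Kähler manifolds, finite-index subgroups or retracts. As consequences, we prove the quasi-projective $K(\pi,1)$ conjecture of Blasco-García and Cogolludo-Agustín and classify the Kähler Artin groups. We also classify the quasi-projective Coxeter groups and, more generally, the quasi-projective Shephard groups with even vertex labels.

## 1. Introduction

Let $(W,S)$ be a Coxeter system with $S$ finite and Coxeter matrix $(m_{st})$. Its Artin group is

$$A=\Big\langle \sigma_s\ (s\in S)\ \Big|\ \underbrace{\sigma_s\sigma_t\sigma_s\cdots}_{m_{st}}=\underbrace{\sigma_t\sigma_s\sigma_t\cdots}_{m_{st}}\quad (s\ne t,\ m_{st}<\infty)\Big\rangle .$$

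Choose labels $p_s\in\{0,2,3,\dots\}$ with $p_s=p_t$ whenever $m_{st}$ is odd. The corresponding *Shephard group* is $G=A/\langle\!\langle\sigma_s^{p_s}\rangle\!\rangle$. It equals $A$ if all $p_s=0$, and $W$ if all $p_s=2$.

The *components* of $(W,S)$ are the connected components of the graph on $S$ in which $s,t$ are joined when $3\le m_{st}\le\infty$. The group $A$ is the direct product of the Artin groups of the components. A component is

- *spherical* if its Tits form is positive definite;
- *affine* if its Tits form is positive semidefinite and degenerate;
- *free* if $m_{st}=\infty$ for all distinct $s,t$ in it.

Our classification is given by the condition

$$(*)\qquad\text{every component is spherical, affine or free.}$$

A group is *quasi-projective* if it is the fundamental group of a smooth connected complex quasi-projective variety.

### Previous results

- Kapovich and Millson [KM, Theorem 1.1] constructed infinitely many Artin groups that are not fundamental groups of smooth complex algebraic varieties.
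- Dimca, Papadima and Suciu [DPS, Theorem 11.7] proved that a right-angled Artin group is quasi-Kähler if and only if it is a product of free groups. They raised the problem for general Artin groups. Arapura, Dimca and Hain [ADH] extended the right-angled result to normal varieties.
- Artal Bartolo, Cogolludo-Agustín and Matei [ACM1] settled further families, including some triangle Artin groups.
- The most general classification I know of is due to Blasco-García and Cogolludo-Agustín [BC]. It covers Artin groups in which all finite $m_{st}$, $s\neq t$, are even. They conjectured that every quasi-projective Artin group is the fundamental group of an aspherical smooth quasi-projective variety.
- In the compact case, Py [Py] described homomorphisms from Kähler groups to Coxeter groups. He deduced that a right-angled Artin group commensurable with a Kähler group is free abelian of even rank.

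A different generalization of right-angled Artin groups was recently treated by Liu and Xu [LX].

### New results

Call $X$ *admissible* if it is a nonempty Zariski open subset of a compact connected normal complex space $\bar X$ that is bimeromorphic to a compact Kähler manifold. Quasi-Kähler manifolds are admissible. So are all connected normal complex algebraic varieties, by the theorems of Nagata, Chow and Hironaka. Call a group *geometric* if it is the fundamental group of an admissible space.

**Theorem A.** *For an Artin group $A$ with arbitrary labels, the following are equivalent.*

1. *Condition $(*)$ holds.*
2. *$A$ is the fundamental group of an aspherical complement of an algebraic hypersurface in some $\mathbb C^n$.*
3. *$A$ is the fundamental group of a smooth complex algebraic variety.*
4. *Some finite-index subgroup of $A$ is a retract of a geometric group.*

The new implication is (4)⇒(1). The implication (1)⇒(2) assembles known theorems, and (2)⇒(3)⇒(4) is trivial. The resulting implication (3)⇒(2) proves the conjecture of [BC].

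For example, the triangle Artin group with finite labels $a,b,c$ is quasi-projective exactly when $1/a+1/b+1/c\ge1$. The Artin group of type $E_n$ is quasi-projective exactly when $n\le 9$.

**Theorem B.** *Let $G$ be a Shephard group.*

1. *If $(*)$ holds, then $G$ is quasi-projective.*
2. *If $G$ is geometric, then the Coxeter subsystem on $\{s: p_s\text{ is even}\}$ satisfies $(*)$. Here $0$ counts as even.*

*In particular, a Coxeter group, or any Shephard group with all $p_s$ even, is quasi-projective if and only if $(*)$ holds.*

**Corollary C.** *An Artin group has a finite-index subgroup that is the fundamental group of a compact Kähler manifold if and only if it is free abelian of even rank.*

Kapovich and Millson attach an Artin group and a Shephard group to each based arrangement. Their obstruction requires the realization space to have a sufficiently bad singularity. By Theorems A and B, none of these groups is geometric, whatever the arrangement. Indeed, their vertices $v_{00},v_{10},v_{01}$ have even vertex labels and pairwise labels $4,4,\infty$.

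The obstructions come from the following analogue, for noncompact and singular spaces, of a case of Py's theorem. By a *Fuchsian group* we mean a lattice in $\mathrm{PSL}_2(\mathbb R)$.

**Theorem D.** *Let $W$ be an irreducible Coxeter group that is neither spherical nor affine. Let $\Gamma$ be geometric, and let $\rho:\Gamma\to W$ have image of finite index. Then $\ker\rho$ contains a finitely generated normal subgroup $N$ of $\Gamma$ such that $\Gamma/N$ is Fuchsian.*

The key further observation is that the finite generation of $N$ lets us lift this factorization. The map $A\to W$ lifts to $\mathbb Z[R]\rtimes W$, where $R$ is the set of reflections, and $N$ must die there too. Any finite label $m_{st}$ then produces a copy of $\mathbb Z^2$ in a Fuchsian group.

The trees used below are those of Dranishnikov and Januszkiewicz [DJ], which Py applied to Kähler groups. The passage from trees to free quotients follows ideas of Lubotzky [Lu] and Margulis–Vinberg [MV]. The lift to $\mathbb Z[R]\rtimes W$ goes back to Tits [Ti].

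## 2. Pencils

For smooth varieties, Lemmas 1 and 2 are essentially known: see [CKO, Lemma 3] and [Ar, Ba, Ca]. We prove them in the generality we need.

### Standard facts

An *orbifold group* is a group of the form $\pi_1(C^0)/\langle\!\langle\gamma_c^{n_c}\rangle\!\rangle$. Here $C^0$ is the complement of a finite set in a compact Riemann surface, $\gamma_c$ is a loop around the puncture $c$, and $n_c\ge 0$. By uniformization, an orbifold group that is not virtually abelian is Fuchsian. In a Fuchsian group, finite subgroups and centralizers of nontrivial elements are cyclic.

Let $X\subset\bar X$ be admissible. We use the following facts.

**(G1)** The complement of a proper closed analytic subset of a connected normal complex space is connected, and its inclusion is surjective on $\pi_1$.

**(G2)** A connected finite covering $X'\to X$ extends to a finite map $\bar X'\to\bar X$ of normal compact spaces, and deck transformations extend (Grauert–Remmert). The space $X'$ is again admissible [Fu, Va].

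**(G3)** There is a *model*: a bimeromorphic holomorphic map $\nu:\bar Y\to\bar X$ from a compact Kähler manifold, such that $Y=\nu^{-1}(X)$ is the complement of a simple normal crossing divisor $D$. After further blow-ups, any finitely many given meromorphic maps to compact Riemann surfaces are holomorphic on $\bar Y$ (Hironaka). The fibres of $\nu$ are connected, since $\bar X$ is normal.

**(G4)** Consider a nonconstant holomorphic map from a compact connected complex manifold to a compact Riemann surface $C$, restricted to the complement of a simple normal crossing divisor. Over a cofinite subset of $C$ it is a locally trivial fibration (Ehresmann). The fibre is nonempty and has finitely many components, each with finitely generated fundamental group.

### The fibre subgroup

A *pencil* on $X$ is a nonconstant meromorphic map $f:\bar X\dashrightarrow C$ to a compact Riemann surface that has connected fibres on a model where it is holomorphic. Equivalently, its general fibre is connected on a smooth dense Zariski open set $U\subset X$ where it is holomorphic. "General" means over all but finitely many points of $C$.

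Let $N_f\subset\pi_1(X)$ be the image of the fundamental group of a general fibre. By (G1), it does not matter whether this fibre is taken in $U$ or in $Y$.

**Lemma 1.** *Let $f$ be a pencil on $X$, holomorphic on the model $\bar Y$.*

*(a) The subgroup $N_f$ is finitely generated and normal.*

*(b) Let $\bar P\subset\bar Y$ be an irreducible closed analytic subset that meets $Y$ and on which $f$ is nonconstant. Then the image of $\pi_1(\bar P\cap Y)$ in $\pi_1(X)/N_f$ has finite index.*

*(c) If $\pi_1(X)/N_f$ is infinite, then it is an orbifold group.*

*Proof.* (a) Choose a cofinite set $C^0\subset C$ such that $Y^0=Y\cap f^{-1}(C^0)\to C^0$ is a fibration. Its fibre $Z$ is connected, so

$$\pi_1(Z)\to\pi_1(Y^0)\to\pi_1(C^0)\to1$$

is exact. By (G1), $\pi_1(Y^0)\to\pi_1(X)$ is onto. This proves (a). It also shows that $\pi_1(Y^0)\to\pi_1(X)/N_f$ factors through a surjection $\pi_1(C^0)\to\pi_1(X)/N_f$.

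(b) Apply (G4) to a resolution of $\bar P$, shrinking $C^0$ if necessary. The fibre has finitely many components. Hence the image of $\pi_1(\bar P\cap Y^0)$ in $\pi_1(C^0)$ has finite index, and (b) follows.

(c) Let $x\in X$. The fundamental group of each irreducible component of $\nu^{-1}(x)$ maps trivially to $\pi_1(X)$. By (b), $f$ is constant on each component, hence on the connected set $\nu^{-1}(x)$. Since $\nu$ is proper, $f$ descends to a continuous map $X\to C$ with analytic fibres.

Let $X^0\subset X$ be the preimage of $C^0$. As $\pi_1(Y^0)\to\pi_1(X^0)$ is onto, the kernel of the surjection $\pi_1(X^0)\to\pi_1(C^0)$ is the image of $\pi_1(Z)$.

Choose disjoint small discs around the points $c\in C\setminus C^0$, and let $X_c\subset X$ be their preimages. The set $X_c\cap X^0$ is connected, being the image of a bundle with connected fibre over a punctured disc. It is dense in $X_c$. By (G1), the map $\pi_1(X_c\cap X^0)\to\pi_1(X_c)$ is onto. Call its kernel $K_c$.

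By van Kampen's theorem, $\pi_1(X)$ is the quotient of $\pi_1(X^0)$ by the normal closure of the images of the $K_c$. Therefore

$$\pi_1(X)/N_f=\pi_1(C^0)/\langle\!\langle f_*K_c\rangle\!\rangle .$$

Each $f_*K_c$ is a subgroup of $\langle\gamma_c\rangle$, so this is an orbifold group. ∎

In the last proof, if $f:X\to C$ omits the value $c$, then $K_c=1$ and we may take $n_c=0$.

### Existence and descent

**Lemma 2.** *Let $\varphi:\pi_1(X)\to F$ be a surjection onto a free group of finite rank $r\ge3$. Then there is a pencil $f$ on $X$ with $\varphi(N_f)=1$.*

*Proof.* Take a model. We use Deligne's mixed Hodge theory [De1], which applies to the complement of a normal crossing divisor in a compact Kähler manifold. It gives the following.

- Global logarithmic forms on $(\bar Y,D)$ are closed and inject into $H^*(Y,\mathbb C)$.
- The cohomology has a canonical bigrading $I^{p,q}$ compatible with cup products.
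- In degree one, $H^1(Y,\mathbb C)=I^{1,0}\oplus I^{1,1}\oplus I^{0,1}$. Here $I^{1,0}\oplus I^{1,1}=H^0(\bar Y,\Omega^1(\log D))$, and $I^{0,1}$ is the complex conjugate of $I^{1,0}=H^0(\bar Y,\Omega^1)$.

Let $E\subset H^1(Y,\mathbb R)$ be the pull-back of $H^1(F,\mathbb R)$. It has dimension $r$, and the cup product vanishes on it because $H^2(F,\mathbb R)=0$. Write each $u\in E$ as

$$u=\omega_u+\bar\eta_u,$$

with $\omega_u$ logarithmic and $\eta_u$ holomorphic on $\bar Y$. The component of $u\cup v$ in $\bigoplus_q I^{2,q}$ is the class of $\omega_u\wedge\omega_v$. Hence $\omega_u\wedge\omega_v=0$ as a form, for all $u,v\in E$.

A real class in $I^{0,1}$ is zero, so the real-linear map $u\mapsto\omega_u$ is injective. Since $r\ge3$, two of these forms, say $\omega$ and $\omega'$, are linearly independent over $\mathbb C$. Thus $\omega'=h\omega$ for a nonconstant meromorphic function $h$ on $\bar Y$. Both forms are closed, so $dh\wedge\omega=0$. Every $\omega_u$ is a meromorphic multiple of $\omega$, so $dh\wedge\omega_u=0$.

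Blow up the model to make $h:\bar Y\to\mathbb P^1$ holomorphic, and pull back all the forms. The Stein factorization of $h$ gives a pencil $f:\bar Y\to C$. Let $\bar Z$ be a general fibre and put $Z=\bar Z\cap Y$.

Each $\omega_u$ restricts to zero on $Z$, so $u|_Z=[\bar\eta_u|_Z]$. The restriction $H^1(\bar Z,\mathbb C)\to H^1(Z,\mathbb C)$ is injective by (G1), and it commutes with conjugation. Hence $[\bar\eta_u|_{\bar Z}]$ is a real class of type $(0,1)$ on a compact Kähler manifold, and so is zero.

Thus $u|_Z=0$ for all $u\in E$, which means that $\varphi(N_f)\subset[F,F]$. A finitely generated normal subgroup of infinite index in a free group is trivial. Therefore $\varphi(N_f)=1$. ∎

**Lemma 3.** *Let $X'\to X$ be a connected finite Galois covering, and let $f:\bar X'\dashrightarrow C$ be a pencil on $X'$. Suppose that $N_f$ lies in a normal subgroup $K$ of infinite index in $\pi_1(X)$. Then there is a pencil $f_0$ on $X$ such that $N_f$ is a finite-index subgroup of $N_{f_0}$.*

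*Proof.* Let $Q$ be the deck group. Take a model of $X'$ on which all the pencils $f\circ g$, $g\in Q$, are holomorphic.

The group $N_{f\circ g}$ is conjugate to $N_f$ in $\pi_1(X)$, so it lies in $K$. Its image in $\pi_1(X')/N_f$ therefore has infinite index. By Lemma 1(b), $f$ is constant on the general fibres of $f\circ g$. The image of $(f\circ g,f)$ in $C\times C$ is then an irreducible curve of degree one over the first factor, that is, the graph of a holomorphic map.

Applying this to $g^{-1}$, we obtain a unique holomorphic map $a_g:C\to C$ with $f\circ g=a_g\circ f$. By uniqueness, $g\mapsto a_g$ is an action of $Q$ on $C$. So $f$ descends to a meromorphic map

$$f_0:\bar X=\bar X'/Q\dashrightarrow C/Q.$$

Choose a smooth dense Zariski open set $U\subset X$ such that $f$ is holomorphic on its preimage $U'$. Let $Z_0$ be a general fibre of $f_0|_U$. Its preimage in $U'$ is a disjoint union of general fibres of $f|_{U'}$, permuted transitively by $Q$. Each of these is therefore a connected finite covering of $Z_0$. Hence $f_0$ is a pencil, and the normal subgroup $N_{f_0}$ contains $N_f$ with finite index. ∎

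## 3. Coxeter groups and the proof of Theorem D

In this section $(W,S)$ is irreducible and neither spherical nor affine. Standard facts on Coxeter groups can be found in [Da].

The group $W$ acts faithfully on $V=\bigoplus_s\mathbb R\alpha_s$, preserving the Tits form $B(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$. The *roots* are the vectors $w\alpha_s$, and each reflection has two roots $\pm\alpha$. Let $V^\perp$ be the radical of $B$, and put $\bar V=V/V^\perp$.

The form $B$ is indefinite, and $\dim\bar V\ge3$. Indeed, if some $m_{st}$ with $s\ne t$ is finite, then $B$ has a positive definite plane as well as a negative vector. Otherwise $|S|\ge3$, and every principal $3\times3$ minor of $B$ equals $-4$.

We use the following theorem of Benoist and de la Harpe [BH]: *$W$ is Zariski dense in the group of linear automorphisms of $V$ that preserve $B$ and fix $V^\perp$ pointwise.* This group is isomorphic to $\operatorname{Hom}(\bar V,V^\perp)\rtimes O(\bar V)$.

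**Lemma 4.** *Let $W'\subset W$ have finite index.*

*(a) $W'$ is not virtually abelian.*

*(b) A $W'$-invariant subspace of $V$ either lies in $V^\perp$ or equals $V$.*

*(c) Every reflection has infinitely many $W'$-conjugates.*

*(d) Every finite subgroup of $W$ normalized by $W'$ is trivial.*

*Proof.* The Zariski closure of any finite-index subgroup of $W$ contains $\operatorname{Hom}(\bar V,V^\perp)\rtimes SO(\bar V)^\circ$. This group is nonabelian, which gives (a).

It also acts irreducibly on $\bar V$. So an invariant subspace containing a vector $v\notin V^\perp$ surjects onto $\bar V$. The subspace also contains $gv-v$ for all $g$ in the subgroup $\operatorname{Hom}(\bar V,V^\perp)$, and these vectors fill $V^\perp$. This gives (b).

If (c) failed, a finite-index subgroup would preserve the line through a root, contrary to (b).

For (d), let $g$ be an element of the finite subgroup. A finite-index subgroup of $W$ centralizes $g$, and hence preserves $(g-1)V$. Since $g$ has finite order, it is conjugate into a finite standard parabolic subgroup. So $B$ is positive definite on $(g-1)V$. By (b), $(g-1)V=0$. ∎

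**Lemma 5.** *There are a finite-index subgroup $W_0\subset W$ and a surjection $\psi:W_0\to F$ onto a nonabelian free group of finite rank with the following property. If $W'\subset W_0$ has finite index, and $N$ is a finitely generated normal subgroup of $W'$ with $\psi(N)=1$, then $N=1$.*

*Proof.* **Step 1: congruence subgroups.** Let $\Lambda$ be the ring generated by the algebraic integers $2\cos(\pi/m_{st})$, and put $L=\bigoplus_s\Lambda\alpha_s$. This is a free abelian group of finite rank on which $W$ acts faithfully. Let $W(k)$ be the kernel of the action on $L/kL$.

By Minkowski's lemma, $W(3)$ is torsion-free. No root lies in $3L$, so no element of $W(3)$ sends a root to its negative.

**Step 2: a tree.** We recall the construction of [DJ]; see also [Da, §14.1] and [Py, §3]. The wall of a reflection is its fixed set in the Davis complex. It separates the complex into two half-spaces, which correspond equivariantly to the two roots of the reflection.

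Let $\mathcal R$ be a $W(3)$-conjugacy class of reflections. For $r,r'\in\mathcal R$ we have $rr'\in W(3)$. If their walls meet, then $rr'$ has finite order, so $r=r'$. The walls of $\mathcal R$ are thus pairwise disjoint, and they have a dual tree $T_{\mathcal R}$. Its edges are these walls, and its vertices are the components of their complement. The group $W(3)$ acts transitively on the edges, and without inversions by Step 1.

Let $v_{\mathcal R}$ be the vertex containing the point $1\in W$ of the Davis complex. The word length of $w\in W(3)$ is the number of walls separating $1$ from $w$. It therefore equals $\sum_{\mathcal R}d(v_{\mathcal R},wv_{\mathcal R})$. There are finitely many classes $\mathcal R$, and $W(3)$ is infinite. So one of the trees is unbounded. Fix such a tree $T=T_{\mathcal R}$. It has three properties.

- *$T$ has no vertex of valence one.* Otherwise every edge would have such an endpoint, and $T$ would have diameter at most two.
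- *$W(3)$ acts faithfully on $T$.* An element fixing every edge fixes the roots of all reflections in $\mathcal R$. These roots span $V$ by Lemma 4(b).
- *Some vertex has valence at least three.* Otherwise $T$ is a line, and faithfulness contradicts Lemma 4(a).

**Step 3: the free quotient.** The group $W(3)$ has at most two orbits of vertices. At a representative of each orbit, choose three distinct edges if possible, and two otherwise. If $\alpha,\beta$ are roots of distinct chosen edges, then $\alpha\pm\beta\ne0$. Choose a positive multiple $k$ of $3$ such that none of these finitely many vectors lies in $kL$, and put $W_0=W(k)$.

Distinct chosen edges lie in distinct $W_0$-orbits. Since $W_0$ is normal in $W(3)$, every vertex of the finite graph $W_0\backslash T$ has valence at least two, and some vertex has valence at least three. Its Euler characteristic is negative, so $F=\pi_1(W_0\backslash T)$ is nonabelian. Bass–Serre theory [Se, I.5.4] gives a surjection $\psi:W_0\to F$ that kills all vertex stabilizers.

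**Step 4: normal subgroups.** Let $W'$ and $N$ be as in the statement.

First, the only nonempty $W'$-invariant subtree is $T$. Indeed, the distance to such a subtree is bounded, because $W'$ has finitely many orbits of vertices. A vertex at maximal positive distance would have valence one.

Second, $N$ has infinitely many orbits of vertices. Indeed, for a vertex $v$, the map $W_0v\to F$ given by $wv\mapsto\psi(w)$ is well defined, surjective and constant on $N$-orbits.

Suppose that $N$ fixes no vertex. Since $N$ is finitely generated, it contains a hyperbolic element [Se, I.6.5]. It then has a unique minimal nonempty invariant subtree $T_N$, the union of the axes of its hyperbolic elements. The quotient $N\backslash T_N$ is finite: the $N$-translates of the convex hull of a vertex and its images under finitely many generators form an invariant subtree with finite quotient. By uniqueness, $T_N$ is $W'$-invariant, so $T_N=T$. This contradicts the preceding paragraph.

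Thus the fixed subtree of $N$ is nonempty. It is $W'$-invariant, so it equals $T$. By faithfulness, $N=1$. ∎

**Proof of Theorem D.** Write $\Gamma=\pi_1(X)$ with $X$ admissible, and take $W_0,\psi,F$ from Lemma 5. Choose a finite-index normal subgroup $H\subset\Gamma$ such that $\rho(H)\subset W_0$ and $\psi\rho(H)$ lies in a subgroup of index two in $F$. Then $\psi\rho(H)$ is a proper finite-index subgroup of $F$, so it is free of finite rank at least three.

Let $X'\to X$ be the covering corresponding to $H$. Lemma 2 gives a pencil $f$ on $X'$ with $\psi\rho(N_f)=1$. The group $\rho(N_f)$ is finitely generated and normal in $\rho(H)$, so it is trivial by Lemma 5.

Apply Lemma 3 with $K=\ker\rho$. We obtain a pencil $f_0$ on $X$ such that $N=N_{f_0}$ contains $N_f$ with finite index. Then $\rho(N)$ is finite and normalized by $\rho(\Gamma)$, so it is trivial by Lemma 4(d).

By Lemma 1(a), $N$ is finitely generated and normal. The quotient $\Gamma/N$ surjects onto $\rho(\Gamma)$, so it is not virtually abelian. By Lemma 1(c) it is an orbifold group, and hence it is Fuchsian. ∎

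## 4. The obstruction

We continue to assume that $(W,S)$ is irreducible and neither spherical nor affine. Let $G$ be a Shephard group on $(W,S)$ with all $p_s$ even. This includes the case $G=A$.

Let $R$ be the set of reflections. Put $p_r=p_s$ if $r\in R$ is conjugate to $s\in S$. This is well defined, because two elements of $S$ are conjugate exactly when they are joined by a path of odd labels. Let

$$M=\bigoplus_{r\in R}(\mathbb Z/p_r\mathbb Z)\,e_r,\qquad w\cdot e_r=e_{wrw^{-1}}.$$

For $s\ne t$ with $m=m_{st}<\infty$, let $\delta_{st}\in M$ be the sum of the $e_r$ over the $m$ reflections of the dihedral group $\langle s,t\rangle$.

**Lemma 6.** *There is a homomorphism $\theta:G\to M\rtimes W$ with $\theta(\sigma_s)=(e_s,s)$. For $s\neq t$ with $m=m_{st}<\infty$, it satisfies*

$$\theta(\sigma_s^2)=(2e_s,1),\qquad \theta\big((\sigma_s\sigma_t)^m\big)=(2\delta_{st},1).\tag{1}$$

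*Proof.* The alternating product $(e_s,s)(e_t,t)\cdots$ with $n$ factors has first coordinate $\sum_{j=0}^{n-1}e_{(st)^js}$. For $n=m$ this is $\delta_{st}$, which is symmetric in $s$ and $t$. So the Artin relations hold. For $n=2m$ it is $2\delta_{st}$. Finally, $(e_s,s)^2=(2e_s,1)$, so $(e_s,s)^{p_s}=1$ because $p_s$ is even. ∎

**Proposition 7.** *Let $\Gamma$ be geometric, and let $\hat\rho:\Gamma\to M\rtimes W$ be a homomorphism whose projection $\rho:\Gamma\to W$ has image of finite index. Then $\hat\rho$ factors through a Fuchsian quotient of $\Gamma$.*

*Proof.* Take $N$ from Theorem D. Then $\hat\rho(N)$ is a finitely generated subgroup of $M$. Hence the set of $r\in R$ such that some element of $\hat\rho(N)$ has a nonzero $e_r$-coordinate is finite.

Since $N$ is normal and $M$ is abelian, this set is invariant under conjugation by $\rho(\Gamma)$. By Lemma 4(c) it is empty. So $\hat\rho(N)=1$. ∎

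We now return to an arbitrary Coxeter system. Recall that if $m=m_{st}<\infty$, the Artin relation implies that $(\sigma_s\sigma_t)^m$ commutes with $\sigma_s$ and $\sigma_t$.

**Proof of Theorem A, (4)⇒(1).** Suppose that a component $S_1$ is not spherical, affine or free. Let $W_1$ be its Coxeter group, and choose distinct $s,t\in S_1$ with $m=m_{st}<\infty$. Projecting to the factor given by $S_1$ and applying Lemma 6, we get

$$\theta:A\to M\rtimes W_1,$$

where $M$ is free abelian on the reflections of $W_1$.

By (4), there are a finite-index subgroup $A'\subset A$, a geometric group $\Gamma$, and homomorphisms $i:A'\to\Gamma$ and $\pi:\Gamma\to A'$ with $\pi i=\mathrm{id}$. By Proposition 7, $\theta\pi$ factors through a Fuchsian group $\Phi$. Hence $\theta|_{A'}=\theta\pi i$ also factors through $\Phi$.

Choose $j\ge1$ such that the commuting elements $\sigma_s^{2j}$ and $(\sigma_s\sigma_t)^{mj}$ lie in $A'$. By (1), their images under $\theta$ are $2je_s$ and $2j\delta_{st}$. These are linearly independent, because $e_t$ occurs in $\delta_{st}$. So the images of the two elements in $\Phi$ generate a copy of $\mathbb Z^2$. A Fuchsian group contains no such subgroup. ∎

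**Proof of Theorem B(2).** Suppose that a component $S_1$ of the subsystem on $\{s:p_s\text{ even}\}$ is not spherical, affine or free. Let $W_1$ be its Coxeter group.

For $s\in S_1$ and $t\notin S_1$, the label $m_{st}$ is even or infinite. Killing the generators outside $S_1$ therefore maps $G$ onto the Shephard group of $S_1$. Lemma 6 gives $\theta:G\to M\rtimes W_1$, and by Proposition 7 this map factors through a Fuchsian quotient $\Phi$ of $G$.

Choose distinct $s,t\in S_1$ with $m=m_{st}<\infty$, and let $a,b\in\Phi$ be the images of $\sigma_s,\sigma_t$. The group $\langle a,b\rangle$ surjects onto the dihedral group of order $2m\ge4$, so it is not cyclic. It centralizes $(ab)^m$, and therefore $(ab)^m=1$.

By (1), $2\delta_{st}=0$, which forces $p_s=p_t=2$. Now $a^2=b^2=(ab)^m=1$, so $\langle a,b\rangle$ is a finite noncyclic subgroup of $\Phi$. This is impossible. ∎

## 5. Realization

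**Proof of Theorem A, (1)⇒(2).** A product of aspherical affine hypersurface complements is again one. It therefore suffices to treat a single component.

*Free type.* Take $\mathbb C$ with $|S|$ points removed.

*Spherical type.* By Chevalley's theorem, $V_{\mathbb C}/W\cong\mathbb C^{|S|}$. The image of the reflecting hyperplanes is a hypersurface. Its complement has fundamental group $A$ by Brieskorn [Br], and is aspherical by Deligne [De2].

*Affine type.* Write $W=Q^\vee\rtimes W_{\rm fin}$, where $Q^\vee$ is the coroot lattice of a root system of rank $n$. The group $W$ acts on $\mathbb C^n$, with reflecting hyperplanes $\{\alpha=k\}$ for roots $\alpha$ and integers $k$. The quotient by $W$ of the complement of these hyperplanes has fundamental group $A$ by Nguyễn Việt Dũng [Ng]. It is aspherical by Paolini and Salvetti [PS].

This quotient is algebraic. Indeed, $\mathbb T=\mathbb C^n/Q^\vee$ is an algebraic torus whose character lattice is the weight lattice, and $\mathbb T/W_{\rm fin}\cong\mathbb C^n$ by [Bo, VI, §3.4]. Write $e^\alpha$ for the character $\exp(2\pi i\alpha)$ of $\mathbb T$. The image of the hyperplanes is the zero set of the invariant regular function $\prod_\alpha(1-e^\alpha)$. ∎

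This completes the proof of Theorem A.

In each of these realizations, every $\sigma_s$ is a meridian of the hypersurface. In the spherical and affine cases, $\sigma_s$ is the image of a half-turn around the wall of $s$. At a general point of that wall, the quotient map has the transverse form $z\mapsto z^2$.

**Proof of Theorem B(1).** Write $A=\pi_1(\mathbb C^n\setminus\mathcal D)$ as above. Let $\mathcal D_i=\{h_i=0\}$ be the irreducible components of $\mathcal D$, with $h_i$ irreducible, and let $\mu_i$ be a meridian of $\mathcal D_i$. Meridians of the same component are conjugate, so

$$G=A/\langle\!\langle\mu_i^{n_i}\rangle\!\rangle$$

for suitable integers $n_i\ge0$. Such quotients are known to be quasi-projective [ACM2, Proposition 1.19]. Here is a direct construction.

Let $I=\{i:n_i>0\}$. Let $U$ be obtained from $\mathbb C^n$ by removing the singular locus of $\mathcal D$ and the $\mathcal D_i$ with $i\notin I$. Put

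$$\hat U=\{(x,u)\in U\times\mathbb C^I: u_i^{n_i}=h_i(x)\text{ for all } i\in I\},$$

$$E=\prod_{i\in I}\{v\in\mathbb C^3: v_1^{n_i}+v_2^{n_i}+v_3^{n_i}=1\}.$$

Both varieties are smooth. The variety $E$ is simply connected, being a product of two-dimensional Milnor fibres of Fermat polynomials.

Let $K$ be the product over $i\in I$ of the groups of $n_i$-th roots of unity. It acts on $\hat U$ by multiplying the $u_i$, and it acts freely on $E$ by scalars. So $X=(\hat U\times E)/K$ is smooth and quasi-projective.

The dense open part of $X$ over $\mathbb C^n\setminus\mathcal D$ is a fibre bundle with fibre $E$. It is therefore connected, with fundamental group $A$. Its complement consists of disjoint smooth irreducible divisors, one for each $i\in I$. The function $h_i$ vanishes to order $n_i$ along the $i$-th divisor, so a meridian of that divisor is conjugate to $\mu_i^{n_i}$. Hence $\pi_1(X)=G$. ∎

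## 6. The compact Kähler case

**Proof of Corollary C.** Complex tori realize the groups $\mathbb Z^{2k}$. Conversely, suppose that a finite-index subgroup $A'\subset A$ is a Kähler group. By Theorem A, condition $(*)$ holds.

Suppose that some component has at least two generators, and write $A=A_1\times A_2$ with $A_1$ the corresponding factor. We claim that a finite-index subgroup $P\subset A_1$ surjects, with finitely generated kernel, onto a group with infinitely many ends. In the free case, take the identity map. In the other two cases, take $P=\pi_1(X)$ and a pencil $f$ as follows.

- In the spherical case, let $X$ be the complement of the reflecting hyperplanes. Choose simple roots $\alpha_s,\alpha_t$, viewed as linear forms, with $m_{st}\ge3$. Put $f=\alpha_s/\alpha_t$. The general fibre is Zariski open in a hyperplane, and $f$ omits at least $m_{st}$ points of $\mathbb P^1$.
- In the affine case, let $X=\mathbb T\setminus\bigcup_\alpha\{e^\alpha=1\}$. Let $f$ be a primitive character of $\mathbb T$ of which some $e^\alpha$ is a power. The general fibre is Zariski open in a translate of a subtorus, and $f$ omits $0,1,\infty$.

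In both cases $P/N_f$ surjects onto the free group of rank two. By Lemma 1(c) and the remark after it, $P/N_f$ is the orbifold group of a noncompact curve. It is thus a free product of cyclic groups that is not virtually cyclic, so it has infinitely many ends. This proves the claim.

The group $A'\cap(P\times A_2)$ is Kähler, since it has finite index in $A'$. It too surjects with finitely generated kernel onto a group with infinitely many ends. By the theorem of Arapura, Bressler and Ramachandran [ABR], no Kähler group does this.

So every component has one generator, and $A=\mathbb Z^{|S|}$. Finally, $|S|=b_1(A')$ is even. ∎

Theorem B does not classify Shephard groups that have odd vertex labels. For those groups it gives a sufficient condition and a necessary condition, which need not coincide.
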